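\documentclass[a4paper,12pt]{amsart}
\usepackage{amssymb,amsmath,amsthm,enumerate}
\numberwithin{equation}{section}
\newtheorem{letterthm}{Theorem}
\renewcommand{\theletterthm}{\Alph{letterthm}}
\newtheorem{lettercor}[letterthm]{Corollary}
\newtheorem{letterdefinition}[letterthm]{Definition}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{definition}[theorem]{Definition}
\newcommand{\C}{\mathbf C}
\newcommand{\N}{\mathbf N}
\newcommand{\R}{\mathbf R}
\newcommand{\Z}{\mathbf Z}
\newcommand{\bS}{\mathbf S^2}
\newcommand{\cE}{\mathcal E}
\newcommand{\cM}{\mathcal M}
\newcommand{\ep}{\varepsilon}
\newcommand{\om}{\omega}
\newcommand{\Om}{\Omega}
\DeclareMathOperator{\Homeo}{Homeo}
\DeclareMathOperator{\Mod}{Mod}
\DeclareMathOperator{\PMod}{PMod}
\DeclareMathOperator{\Var}{Var}
\DeclareMathOperator{\diam}{diam}
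\DeclareMathOperator{\mesh}{mesh}
\DeclareMathOperator{\supp}{supp}
\DeclareMathOperator{\tp}{tp}

\begin{document}

\title[Surface cocycles of Kazhdan groups]{Cocycle rigidity of Kazhdan groups for area-preserving surface homeomorphisms}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that every measurable cocycle from an ergodic action of a Kazhdan group to the area-preserving homeomorphisms of the 2-sphere is measurably conjugate to a cocycle of isometries.
The same holds in genus one and two and, for higher rank simple groups and their lattices, in every genus.
This solves in these cases the cocycle form of Zimmer's surface conjecture, without any differentiability.
As an application, an irreducible lattice has only finite area-preserving actions on the sphere as soon as one factor of the ambient group is Kazhdan.
\end{abstract}

\maketitle

\section*{Introduction}

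Zimmer's surface conjecture predicts that a discrete group with Kazhdan's property (T) can act on a closed surface by area-preserving diffeomorphisms only through a finite quotient, see \cite{Zim84a,Fis}.
The problem has a natural form for cocycles: a group acts on a bundle of surfaces and one asks how much freedom is left in the fibres.
Here finiteness is too much to expect, since infinite Kazhdan groups have ergodic extensions by any compact metrisable group.
The right question is whether the fibres must move isometrically.

In this article we answer this question for homeomorphisms.
The linear tools of the subject are then unavailable.
We replace them by the space of invariant sections of the bundle, which carries an obvious invariant metric and turns out to be itself a surface.

{\bf Background.}
{\it Actions on surfaces.}
Area-preserving actions of non-uniform higher rank lattices were studied by Polterovich and by Franks and Handel \cite{Pol,FH}.
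Brown, Fisher and Hurtado treated cocompact lattices in their work on Zimmer's conjecture \cite{BFH}.
Very recently Lee and Miller proved the surface conjecture: for $r\geq 9$, every measure-preserving $C^r$-action of a discrete Kazhdan group on a closed surface has finite image \cite{LM}.
All these results concern diffeomorphisms.

{\it Cocycles.}
Zimmer showed that cocycles of Kazhdan groups with values in $\mathrm{SL}_2(\R)$ or $\mathrm{SL}_2(\C)$ reduce to compact subgroups \cite{Zim84a}, and Adams and Spatzier obtained the analogue for trees \cite{AS}.
Cocycles of transformations of the circle were investigated by Witte and Zimmer and by Navas \cite{WZ,Nav}.
For surface fibres, Guirardel, Horbez and L\'ecureux proved rigidity of the associated mapping classes when the acting group has higher rank \cite{GHL}.
We know of no published result describing the motion of the fibres themselves.

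{\bf Content and main results.}
Let $G$ be a second countable locally compact group with property (T), acting ergodically on a standard probability space $(\Om,m)$ and preserving $m$.
Let $\Sigma$ be a closed connected orientable surface and $c:G\times\Om\to\Homeo(\Sigma)$ a measurable cocycle.

\begin{letterdefinition}
We say that $c$ is \emph{full} if there is a measurable family $(\mu_\om)$ of fully supported probability measures on $\Sigma$ with $c(g,\om)_*\mu_\om=\mu_{g\om}$.
We say that $c$ is \emph{untwisted} if its image in the mapping class group becomes a coboundary over some ergodic extension of $\Om$.
\end{letterdefinition}

An area-preserving cocycle is full.
Every cocycle is untwisted if $\Sigma$ has genus at most two, or if $G$ is a connected higher rank simple algebraic group over a local field or a lattice in such a group, see Proposition \ref{prop:untwisted}.

\begin{letterdefinition}\label{def:isometric}
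Given an invariant family $(\mu_\om)$, we say that $c$ is \emph{measurably isometric} if there are a compact subgroup $K\subset\Homeo(\Sigma)$, a cocycle $\rho:G\times\Om\to K$, and a measurable family of maps $\phi_\om:\Sigma\to\Sigma$, each injective on a $\mu_\om$-conull set, such that
$$\phi_{g\om}\circ c(g,\om)=\rho(g,\om)\circ\phi_\om\qquad \mu_\om\text{-almost everywhere.}$$
\end{letterdefinition}

The name is justified by a theorem of Ker\'ekj\'art\'o: such a $K$ is conjugate to a group of isometries of a metric of constant curvature.

\begin{letterthm}\label{thm:main}
A full untwisted cocycle of a Kazhdan group is measurably isometric, for every invariant family of probability measures.
In particular, every cocycle of area-preserving homeomorphisms of $\bS$ is measurably conjugate to a cocycle with values in $\mathrm O(3)$.
\end{letterthm}

Since a fibre bundle is measurably trivial, we obtain at once the following.

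\begin{lettercor}
Let $G$ be a connected higher rank simple algebraic group over a local field, or a lattice in one.
Suppose that $G$ acts continuously by bundle homeomorphisms on a $\Sigma$-bundle over a manifold, and preserves a probability measure that is ergodic on the base and fully supported on almost every fibre.
Then the action is measurably an isometric extension of the base.
\end{lettercor}

Cocycles also give access to actions of groups that are not Kazhdan, such as irreducible lattices in $\mathrm{SO}(3,2)\times\mathrm{SO}(4,1)$ or in $\mathrm{SL}_3(\R)\times\mathrm{SU}(2,1)$.

\begin{lettercor}\label{cor:lattice}
Let $H$ be a connected semisimple Lie group with finite centre and no compact factor, one of whose simple factors has property (T).
Let $\Gamma$ be an irreducible lattice in $H$, or any countable Kazhdan group.
Every action of $\Gamma$ on $\bS$ by homeomorphisms preserving a fully supported probability measure has finite image.
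\end{lettercor}

We do not know whether ``untwisted'' can be dropped for arbitrary Kazhdan groups in genus at least three.
We also do not claim that the maps $\phi_\om$ are continuous.

{\bf Plan of the article.}
Section \ref{sec:prelim} collects the classical results that we use.

In Section \ref{sec:tools} we study the metric space $J$ of invariant sections of $c$.
Finitely many sections define a braid cocycle, as in the work of Gambaudo and Ghys \cite{GG}, and property (T) makes this cocycle trivial.
Consequently the sections cannot be too symmetric.
Ramsey's theorem then shows that, over a suitable extension of $\Om$, the space $J$ is compact and accounts for all invariant measures.

In Section \ref{sec:main} we prove that $J$ is homeomorphic to $\Sigma$.
By straightening triangulations in a hyperbolic metric we extend finite families of sections to spheres of almost invariant sections.
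These spheres converge to $J$.
The spectral gap, applied to a winding number, prevents them from folding or pinching, so that the limit is again a sphere.
Theorem \ref{thm:main} follows.

Section \ref{sec:examples} contains the proof of Corollary \ref{cor:lattice} and some examples.

\section{Preliminaries}\label{sec:prelim}

We refer to \cite{BHV} for property (T), to \cite{Zim84b} for cocycles, and to \cite{FM} for mapping class groups.

{\bf Convention.}
The group $G$ and the surface $\Sigma$ are as in the introduction.
A \emph{system} is a measure-preserving action of $G$ on a standard probability space.
An \emph{extension} of $\Om$ is a system with an equivariant measure-preserving map to $\Om$, and cocycles are pulled back to extensions without change of notation.
Identities in $g$ and $\om$ hold for each $g$ and almost every $\om$.
We use point realisations and ergodic decompositions freely.
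We embed $\Sigma$ in $\R^3$ and write $d$ for the Euclidean distance.
The unit sphere $\bS$ is identified with $\C\cup\{\infty\}$.
Groups of homeomorphisms carry the uniform topology.

\subsection{Kazhdan groups and cocycles}

Property (T) provides a compact set $S\subset G$ and a constant $C_0$ such that
\begin{equation}\label{eq:gap}
\Var(f)\leq C_0\int_S\|f\circ s-f\|_2^2\,ds
\end{equation}
for every ergodic system and every square-integrable function $f$ on it.
Conversely, a system satisfying \eqref{eq:gap} on a dense subspace of $L^2$ is ergodic.

A cocycle satisfies $c(gh,\om)=c(g,h\om)c(h,\om)$.
It is a \emph{coboundary} if $c(g,\om)=b(g\om)b(\om)^{-1}$ for some measurable $b$.
A countable group is \emph{poly-free} if it has a finite subnormal series with free quotients.

\begin{proposition}\label{prop:free}
A cocycle from an ergodic system to a poly-free group is a coboundary.
\end{proposition}

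\begin{proof}
By \cite{AS}, a cocycle with values in a countable group acting without inversions on a tree is cohomologous into a vertex stabiliser.
This settles the case of a free group.
The general case follows by induction on the length of the series.
\end{proof}

\subsection{Invariant measures of skew products}

Let $(\Om,m)$ be an ergodic system and $Z$ a compact metric space.
A \emph{test function} is a bounded measurable function on $\Om\times Z$ that is continuous in the second variable.
Let $\cM(\Om,Z)$ be the set of probability measures on $\Om\times Z$ with first marginal $m$, with the topology of convergence on test functions.
It is a bounded weak* closed subset of the dual of $L^1(\Om,C(Z))$, hence compact and metrisable.

A cocycle $c$ with values in $\Homeo(Z)$ defines an action $g(\om,z)=(g\om,c(g,\om)z)$ that preserves the class of test functions.
Write $\cE(\Om,Z)\subset\cM(\Om,Z)$ for the set of ergodic invariant measures.
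The ergodic components of any invariant element of $\cM(\Om,Z)$ lie in $\cE(\Om,Z)$.
The next fact is a relative version of a theorem of Glasner and Weiss \cite{GW}.

\begin{proposition}\label{prop:closed}
The set $\cE(\Om,Z)$ is compact.
\end{proposition}

\begin{proof}
Test functions are dense in $L^2(\lambda)$ for every $\lambda\in\cM(\Om,Z)$.
Thus $\cE(\Om,Z)$ is defined by invariance and by \eqref{eq:gap} on test functions, and these conditions are closed.
\end{proof}

\begin{lemma}\label{lem:full}
A cocycle with values in $\Homeo(\Sigma)$ is full if and only if, for every non-null $E\subset\Om$ and every nonempty open $O\subset\Sigma$, some $\lambda\in\cE(\Om,\Sigma)$ charges $E\times O$.
\end{lemma}

\begin{proof}
The direct implication follows from the ergodic decomposition.
Conversely, let $(\lambda_i)_{i\geq1}$ be dense in $\cE(\Om,\Sigma)$.
Since $\lambda\mapsto\lambda(E\times O)$ is lower semicontinuous, the measure $\sum_i2^{-i}\lambda_i$ charges every such set $E\times O$.
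Almost all of its fibre measures are therefore fully supported.
\end{proof}

Note that a full cocycle remains full over any extension.

\subsection{Surfaces}\label{sec:surfaces}

Fix distinct points $p_1,p_2,\dots$ of $\bS$ and put $P_n=\{p_1,\dots,p_n\}$.
For two homeomorphisms that agree on $P_n$ we write $F\simeq F'$ if they are isotopic relative to $P_n$.

{\bf Mapping classes.}
The group $\Homeo_+(\bS)$ of orientation-preserving homeomorphisms is path-connected.
Let $\PMod_n$ be the discrete group of isotopy classes of those that fix $P_n$ pointwise.
It is poly-free by the Birman exact sequence.
The group of orientation-preserving classes that preserve $P_4$ and fix $p_4$ is $\mathrm{PSL}_2(\Z)$, whose finite subgroups are cyclic.

{\bf Geodesics.}
For each $n\geq4$ fix a complete hyperbolic metric of finite area on $\bS\setminus P_n$.
A triangulation of $\bS$ with vertex set $P_n$ is \emph{straight} if its edges are geodesics.
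Any triangulation with vertex set $P_n$ is carried to a straight one by a homeomorphism $\psi\simeq\mathrm{id}$.
Moreover, if two geodesic edges $e,e'$ cross, then $e$ meets $\psi(e')$ for every $\psi\simeq\mathrm{id}$.

{\bf Continua.}
If two points lie in different components of a compact set $B\subset\bS$, then a Jordan curve disjoint from $B$ separates them (Zoretti's theorem, see \cite{Why42}).
Each component of the complement of a continuum in $\bS$ is simply connected.
We will also use the following two theorems.

\begin{theorem}[Bing \cite{Bing}]\label{thm:Bing}
A locally connected metric continuum with more than one point, which is separated by each of its Jordan curves and by no pair of points, is homeomorphic to $\bS$.
\end{theorem}

\begin{theorem}[Ker\'ekj\'art\'o \cite{Ker}, see also \cite{Kol}]\label{thm:Ker}
A compact subgroup of $\Homeo(\bS)$ is conjugate to a closed subgroup of $\mathrm O(3)$.
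\end{theorem}

\begin{proposition}\label{prop:untwisted}
Every cocycle $G\times\Om\to\Homeo(\Sigma)$ is untwisted if $\Sigma$ has genus at most two, or if $G$ is a connected higher rank simple algebraic group over a local field or a lattice in one.
\end{proposition}

\begin{proof}
Consider a cocycle with values in a countable group $M$, and a finite index subgroup $M_0\subset M$.
Over an ergodic component of $\Om\times M/M_0$ the cocycle is cohomologous into $M_0$.
By Proposition \ref{prop:free} it thus suffices that the mapping classes be cohomologous into a virtually poly-free group.
In genus at most two the whole extended mapping class group is virtually poly-free.
Indeed, it is $\Z/2$ or $\mathrm{GL}_2(\Z)$ in genus zero or one, and in genus two a finite index subgroup embeds in $\PMod_6$ by the Birman--Hilden theorem.
In the remaining cases the mapping classes are cohomologous into a finite group by \cite{GHL}.
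\end{proof}

\section{Tools and general results for invariant sections}\label{sec:tools}

In this section $(\Om,m)$ is an ergodic system and $c$ is a cocycle with values in $\Homeo(\Sigma)$.

\subsection{The space of invariant sections}

Let $L(\Om)$ be the space of measurable maps $\Om\to\Sigma$, up to null sets, with the complete metric
$$D(a,b)=\int_\Om d(a(\om),b(\om))\,dm(\om).$$
An \emph{invariant section} is an $a\in L(\Om)$ satisfying $a(g\om)=c(g,\om)a(\om)$.
These form a closed subset $J(\Om)$.
By ergodicity, two distinct invariant sections differ almost everywhere.
If $\Om'$ is an extension of $\Om$, then $J(\Om)\subset J(\Om')$ isometrically.

\begin{definition}
The cocycle $c$ \emph{splits} over $\Om$ if $J(\Om')=J(\Om)$ for every ergodic extension $\Om'$ of $\Om$.
\end{definition}

Equivalently, every $\lambda\in\cE(\Om,\Sigma)$ is carried by the graph of an invariant section.
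Indeed, the second coordinate is an invariant section over the extension $(\Om\times\Sigma,\lambda)$.
Conversely, the joint law of $\om$ and of an invariant section over an ergodic extension belongs to $\cE(\Om,\Sigma)$.

\begin{lemma}\label{lem:stable}
Assume that $c$ splits over $\Om$.
Let $f_n\in L(\Om)$ be such that $d(f_n(g\om),c(g,\om)f_n(\om))\to0$ in measure for every $g\in G$.
Then a subsequence of $(f_n)$ converges to a point of $J(\Om)$.
In particular $J(\Om)$ is compact.
\end{lemma}

\begin{proof}
Pass to a subsequence along which the graph measures of the $f_n$ converge to some $\lambda\in\cM(\Om,\Sigma)$.
Given a test function $\varphi$, put $\varphi_n(\om)=\varphi(\om,f_n(\om))$.
By hypothesis,
$$\varphi_n(g\om)-(\varphi\circ g)(\om,f_n(\om))\longrightarrow0$$
in measure, hence in $L^2$.
Integrating shows that $\lambda$ is invariant.
Applying \eqref{eq:gap} to $\varphi_n$ and using dominated convergence on $S$ shows that $\varphi$ satisfies \eqref{eq:gap} in $L^2(\lambda)$.
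So $\lambda$ is ergodic and is carried by the graph of some $a\in J(\Om)$.
The test function $(\om,z)\mapsto d(a(\om),z)$ gives $D(f_n,a)\to0$.
\end{proof}

\begin{lemma}\label{lem:dense}
Assume that $c$ is full and splits over $\Om$.
If $(a_i)$ is dense in $J(\Om)$, then $(a_i(\om))$ is dense in $\Sigma$ for almost every $\om$.
\end{lemma}

\begin{proof}
Let $O\subset\Sigma$ be nonempty and open, and put $E=\{\om: a_i(\om)\notin O\text{ for all }i\}$.
Each $a\in J(\Om)$ is an almost everywhere limit of some of the $a_i$, so its graph measure does not charge $E\times O$.
Lemma \ref{lem:full} gives $m(E)=0$.
Now let $O$ run over a countable basis.
\end{proof}

\subsection{Markings}

In this subsection and the next, $c$ takes its values in $\Homeo_+(\bS)$.

\begin{lemma}\label{lem:marking}
Let $a_1,\dots,a_n\in J(\Om)$ be distinct, with $n\geq4$.
There is a measurable map $H:\Om\to\Homeo_+(\bS)$ such that
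$$H_\om(p_i)=a_i(\om)\ \text{ for }i\leq n\qquad\text{and}\qquad H_{g\om}\simeq c(g,\om)H_\om.$$
\end{lemma}

\begin{proof}
Choose a measurable $H'$ with the first property.
The class of $(H'_{g\om})^{-1}c(g,\om)H'_\om$ is a cocycle with values in $\PMod_n$.
By Proposition \ref{prop:free} it equals $b(g\om)b(\om)^{-1}$ for some measurable $b$.
Fix a representative of each element of $\PMod_n$ and put $H_\om=H'_\om b(\om)$.
\end{proof}

\begin{lemma}\label{lem:symmetric}
No $\lambda\in\cE(\Om,(\bS)^4)$ is both carried by quadruples of distinct points and invariant under the permutations of the first three points.
\end{lemma}

\begin{proof}
Suppose that $\lambda$ is such a measure.
Apply Lemma \ref{lem:marking} to the four coordinate sections of the system $Y=(\Om\times(\bS)^4,\lambda)$.
A permutation $\tau\in\mathfrak S_3$ acts on $Y$, commutes with $G$, and does not move $\om$.
Hence the mapping class of $H_{\tau y}^{-1}H_y$ is a $G$-invariant function of $y$, and so is a constant $\beta(\tau)$.
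This class fixes $p_4$ and permutes $p_1,p_2,p_3$ according to $\tau$.
The identity
$$H_{\sigma\tau y}^{-1}H_y=(H_{\sigma\tau y}^{-1}H_{\tau y})(H_{\tau y}^{-1}H_y)$$
shows that $\beta$ is a morphism.
It embeds $\mathfrak S_3$ in $\mathrm{PSL}_2(\Z)$, which is impossible.
\end{proof}

\subsection{Existence of a splitting extension}

\begin{proposition}\label{prop:split}
The cocycle $c$ splits over some ergodic extension $\hat\Om$ of $\Om$.
\end{proposition}

\begin{proof}
Fix $\ep>0$.
We first show that the cardinalities of the $\ep$-separated subsets of $J(\Om')$ are bounded, uniformly over all ergodic extensions $\Om'$.
Suppose not, and consider the joint laws of larger and larger separated families, extended to infinite sequences by repeating the last section.
By Proposition \ref{prop:closed} we obtain $\lambda\in\cE(\Om,(\bS)^\N)$ with
\begin{equation}\label{eq:separated}
\int d(z_i,z_j)\,d\lambda\geq\ep\qquad\text{for all }i\neq j.
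\end{equation}
Fix a metric on each compact space $\cM(\Om,(\bS)^k)$.
By Ramsey's theorem, for each $n$ there is an infinite set $I_n\subset\N$ such that, for $k\leq n$, the marginals of $\lambda$ along any two increasing $k$-tuples of $I_n$ are within $1/n$.
Restrict $\lambda$ to the coordinates in $I_n$, relabel them by $\N$, and take a limit point as $n\to\infty$.
The new measure is ergodic and satisfies \eqref{eq:separated}.
Moreover, all subsequences of $((\om,z_i))_i$ now have the same law.
By the theorem of Ryll-Nardzewski \cite{RN} such a sequence is exchangeable.
The points $z_i$ are almost surely distinct by \eqref{eq:separated} and ergodicity.
This contradicts Lemma \ref{lem:symmetric}.

For each $n$ we may therefore choose an ergodic extension $\Om_n$ and a $1/n$-separated set $A_n\subset J(\Om_n)$ of the largest possible cardinality.
Let $\hat\Om$ be an ergodic component of the relatively independent joining of all the $\Om_n$ over $\Om$, chosen so as to extend each of them.
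If $\Om'$ is an ergodic extension of $\hat\Om$, then by maximality every point of $J(\Om')$ is within $1/n$ of $A_n\subset J(\hat\Om)$.
Since $J(\hat\Om)$ is complete, $J(\Om')=J(\hat\Om)$.
\end{proof}

\subsection{Straightening}

Fix $n\geq4$.
For $F\in\Homeo_+(\bS)$ define
$$\mesh(F)=\inf_T\ \max_{\Delta\in T}\ \diam F(\Delta),$$
where $T$ runs over the straight triangulations with vertex set $P_n$ and $\Delta$ over their closed triangles.
This is a continuous function of $F$.

\begin{lemma}\label{lem:straight}
\begin{enumerate}[(i)]
\item If every point of $\bS$ is within $\delta$ of $F(P_n)$, then there is $F'\simeq F$ with $\mesh(F')\leq2\delta$.
\item If $F\simeq F'$, then $d(F(p),F'(p))\leq\mesh(F)+\mesh(F')$ for all $p\in\bS$.
\end{enumerate}
\end{lemma}

\begin{proof}
(i) We may assume that $\delta<1$.
The convex hull of $F(P_n)$ then contains the origin in its interior.
The plane of each face cuts off an open cap containing no point of $F(P_n)$, so the cap has radius at most $\delta$.
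Subdivide the faces by diagonals and project radially.
We obtain a triangulation $T_0$ with vertex set $F(P_n)$ whose triangles have diameter at most $2\delta$.
Choose $\psi\simeq\mathrm{id}$ that straightens $F^{-1}(T_0)$, and put $F'=F\psi^{-1}$.

(ii) Let $\Delta,\Delta'$ be triangles containing $p$ in two straight triangulations.
It suffices to show that $F(\Delta)$ meets $F'(\Delta')$.
This is clear if they share a vertex.
Otherwise they lift to two intersecting ideal triangles of the hyperbolic plane with no common vertex.
Hence an edge $e$ of $\Delta$ crosses an edge $e'$ of $\Delta'$.
Since $F^{-1}F'\simeq\mathrm{id}$, the arcs $e$ and $F^{-1}F'(e')$ meet, as required.
\end{proof}

\section{Rigidity of surface cocycles}\label{sec:main}

\subsection{The invariant sections form a sphere}

The following theorem is the heart of the article.
The last two claims of its proof follow the ideas of Whyburn on regular convergence of spheres \cite{Why35}.

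\begin{theorem}\label{thm:sphere}
Let $c$ be a full cocycle with values in $\Homeo_+(\bS)$ that splits over $\Om$.
Then $J(\Om)$ is homeomorphic to $\bS$.
\end{theorem}

\begin{proof}
Write $J=J(\Om)$ and $L=L(\Om)$.
By Lemmas \ref{lem:stable} and \ref{lem:dense} the space $J$ is compact and infinite.
Fix a dense sequence $(a_i)$ of distinct points of $J$.

{\bf Claim 1:} There are measurable maps $F^n:\Om\to\Homeo_+(\bS)$ with $F^n_\om(p_i)=a_i(\om)$ for $i\leq n$, such that
$$F^n_{g\om}(F^n_\om)^{-1}\longrightarrow c(g,\om)\quad\text{uniformly,}$$
for every $g$ and almost every $\om$.

Put $\delta_n(\om)=\max_{z\in\bS}\min_{i\leq n}d(z,a_i(\om))$.
It is positive and tends to $0$ almost everywhere by Lemma \ref{lem:dense}.
Let $H^n$ be given by Lemma \ref{lem:marking} for $a_1,\dots,a_n$, and let $(\psi_j)$ be dense in $\{\psi:\psi\simeq\mathrm{id}\}$.
Define $F^n_\om=H^n_\om\psi_j$, where $j$ is the first index for which the mesh is less than $3\delta_n(\om)$.
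Such an index exists by Lemma \ref{lem:straight}(i).
We have $F^n_{g\om}\simeq c(g,\om)F^n_\om$.
Both meshes tend to $0$, the second because $c(g,\om)$ is uniformly continuous.
Lemma \ref{lem:straight}(ii) proves the claim.

{\bf Notation.}
The map $\Phi_n:\bS\to L$ given by $\Phi_n(p)(\om)=F^n_\om(p)$ is continuous and injective.
Its image $J_n$ is thus a topological sphere containing $a_1,\dots,a_n$.

{\bf Claim 2:} The spheres $J_n$ converge to $J$ for the Hausdorff distance.

By Claim 1, any sequence $x_n\in J_n$ satisfies the hypothesis of Lemma \ref{lem:stable}, and so do its subsequences.
Hence $\sup_{x\in J_n}D(x,J)\to0$.
The other half follows from the density of $(a_i)$.
Note that $J\cup\bigcup_nJ_n$ is therefore compact.

{\bf Claim 3:} For every $r>0$ there is $\ep>0$ with the following property for all large $n$.
If a Jordan curve $C\subset J_n$ separates $x$ from $y$ in $J_n$ and is at distance at least $r$ from both, then $D(x,y)\geq\ep$ and $\diam C\geq\ep$.

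Consider the set $X=\{(x,y,p,q)\in(\bS)^4:\{x,y\}\cap\{p,q\}=\emptyset\}$ and the cross-ratio
$$\chi:X\to\C^*,\qquad\chi(x,y,p,q)=\frac{(q-x)(p-y)}{(q-y)(p-x)}.$$
It equals $1$ on the subset $X_0$ where $x=y$ or $p=q$.
Given $h\in\Homeo_+(\bS)$, follow an isotopy from the identity to $h$.
This produces a continuous logarithm $W_h:X\to\C$ of $(\chi\circ h)/\chi$ that vanishes on $X_0$.
We have
\begin{equation}\label{eq:W}
W_{h_n}(z_n)\to0\qquad\text{if }h_n\to h\text{ uniformly and }z_n\to z\in X_0.
\end{equation}
Indeed, on a small connected neighbourhood of $z$ the functions $(\chi\circ h_n)/\chi$ are close to $1$ for large $n$.
As $W_{h_n}(z)=0$, the function $W_{h_n}$ is the principal logarithm there.

Suppose that the claim fails.
Along a subsequence we find $x_n,y_n,C_n$ as in the statement with $D(x_n,y_n)\to0$ or $\diam C_n\to0$.
Write $x_n=\Phi_n(\xi_n)$ and $y_n=\Phi_n(\eta_n)$, and let $\gamma_n:[0,1]\to\bS$ run once around $\Phi_n^{-1}(C_n)$.
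Put
$$z_n(t,\om)=F^n_\om(\xi_n,\eta_n,\gamma_n(0),\gamma_n(t))\in X,$$
and let $t\mapsto\ell_n(t,\om)$ be the continuous logarithm of $\chi(z_n(t,\om))$ with $\ell_n(0,\om)=0$.
Since $\gamma_n$ separates $\xi_n$ from $\eta_n$, we have $\ell_n(1,\om)=\pm2\pi i$.
Moreover, with $h_n=F^n_{g\om}(F^n_\om)^{-1}$,
\begin{equation}\label{eq:ell}
\ell_n(t,g\om)-\ell_n(t,\om)=W_{h_n}(z_n(t,\om)),
\end{equation}
because both sides are continuous logarithms of the same function of $t$ and vanish at $t=0$.

The integral of $\min(1,|\ell_n(t,\cdot)|)$ is continuous in $t$ and goes from $0$ to $1$.
Choose $t_n$ so that
$$u_n=\min(1,|\ell_n(t_n,\cdot)|)\quad\text{satisfies}\quad\int u_n\,dm=\tfrac12.$$
By Claim 2 we may assume that the four coordinates of $z_n(t_n,\cdot)$ converge, in $L$ and almost everywhere, to sections $x,y,p,q\in J$.
The sets $\{x,y\}$ and $\{p,q\}$ are at distance at least $r$, so their values are disjoint almost everywhere.
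Also $x=y$ or $p=q$.
Hence $z_n(t_n,\om)$ converges to a point of $X_0$ for almost every $\om$.

It follows that the distance from $\ell_n(t_n,\om)$ to $2\pi i\Z$ tends to $0$.
Thus $u_n(1-u_n)\to0$ almost everywhere and $\Var(u_n)\to1/4$.
On the other hand, Claim 1 together with \eqref{eq:W} and \eqref{eq:ell} gives $u_n\circ g-u_n\to0$ almost everywhere for every $g$.
This contradicts \eqref{eq:gap} and proves the claim.

{\bf Claim 4:} For every $r>0$ there is $\ep>0$ such that, for all large $n$, any two points of $J_n$ at distance less than $\ep$ are joined in $J_n$ by a path of diameter at most $r$.

Take $\ep<r/6$ given by Claim 3 for $r/6$.
Let $x,y\in J_n$ satisfy $D(x,y)<\ep$, and let $B$ be the closed ball of $J_n$ with centre $x$ and radius $r/3$.
If $x$ and $y$ were in different components of $B$, a Jordan curve in $J_n\setminus B$ would separate them, contradicting Claim 3.
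So they lie in one component of the open ball of radius $r/2$, and this component is path-connected.

{\bf Claim 5:} The space $J$ is a locally connected continuum, and no set of one or two points separates it.

A Hausdorff limit of continua is connected.
Given two close points of $J$, approximate them in $J_n$, join the approximations by the paths of Claim 4, and take a Hausdorff limit.
This gives a small subcontinuum of $J$ containing both points, so $J$ is locally connected.

Suppose that $J\setminus E$ is the disjoint union of two nonempty open sets $U,V$, where $E$ has one or two points.
The function equal to $D(\cdot,E)$ on $U\cup E$ and to $-D(\cdot,E)$ on $V$ is continuous on $J$.
Extend it to a continuous function $\varphi$ on $L$.
Choose $x\in U$, $y\in V$ and $r>0$ with $D(\{x,y\},E)>3r$, and choose $x_n,y_n\in J_n$ tending to $x,y$.
Let $\ep$ be given by Claim 3.
Take $\eta>0$ such that $4\eta$ is less than $\ep$, than $r$, and than the distance between distinct points of $E$.

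For large $n$, the points $x_n,y_n$ lie in different components of the compact set $J_n\cap\{|\varphi|\geq\eta\}$.
So they are separated by a Jordan curve in $J_n\cap\{|\varphi|<\eta\}$.
By Claim 2 this last set is within $2\eta$ of $E$ for large $n$.
The curve, being connected, is within $2\eta$ of a single point of $E$.
It thus has diameter less than $\ep$ and is at distance at least $r$ from $x_n$ and $y_n$.
This contradicts Claim 3.

{\bf Claim 6:} Every Jordan curve $C\subset J$ separates $J$.

We have $C\neq J$ by Claim 5.
Suppose that $J\setminus C$ is connected.
Extend a homeomorphism from $C$ to the circle to a continuous circle-valued map $\theta$ on the open $r$-neighbourhood $N$ of $C$ in $L$, for some $r>0$.
Since $J\setminus C$ is connected, locally connected and locally compact, it contains a nonempty continuum $E$ that includes all points of $J$ at distance at least $r/2$ from $C$.
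Fix $\eta>0$ with $3\eta<\min(r,D(E,C))$.

Subdivide $C$ finely, approximate the subdivision points in $J_n$, and join them using Claim 4.
For large $n$ we get a loop $\gamma$ in $J_n$, within $\eta$ of $C$, such that $\theta\circ\gamma$ has degree one.

Let $\ep<\eta/2$ be given by Claim 4 for $\eta/2$.
Take $n$ so large that the Hausdorff distance from $J_n$ to $J$ is less than $\ep/4$.
The points of $J_n$ within $\ep/4$ of $E$ include all of $J_n\setminus N$.
Since $E$ is connected, any two of them are linked by a chain of such points with steps less than $\ep$.
By Claim 4 they all lie in one component $E_n$ of the closed $\eta$-neighbourhood of $E$ in $J_n$.
The loop $\gamma$ avoids the continuum $E_n$, so it is null-homotopic in $J_n\setminus E_n\subset N$.
This contradicts the fact that $\theta\circ\gamma$ has degree one.

Claims 5 and 6 and Theorem \ref{thm:Bing} complete the proof.
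\end{proof}

\subsection{Other surfaces}

\begin{proposition}\label{prop:surface}
A full untwisted cocycle with values in $\Homeo(\Sigma)$ splits over some ergodic extension $\hat\Om$ for which $J(\hat\Om)$ is homeomorphic to $\Sigma$.
\end{proposition}

\begin{proof}
Conjugating $c$ by a measurable map $\Om\to\Homeo(\Sigma)$ preserves fullness and splitting, and changes the space of invariant sections by a homeomorphism.
After passing to an extension we may thus assume that each $c(g,\om)$ is isotopic to the identity.
For the sphere we conclude by Proposition \ref{prop:split} and Theorem \ref{thm:sphere}.

Otherwise write $\Sigma=\R^2/\pi$.
We lift $c$ to a cocycle $\tilde c$ of homeomorphisms of $\R^2$ commuting with $\pi$.
In genus at least two, each $c(g,\om)$ has a unique lift commuting with $\pi$.
On the torus all lifts commute with $\pi$.
There we first pass to an extension with an invariant section, for instance $(\Om\times\Sigma,\lambda)$ with $\lambda\in\cE(\Om,\Sigma)$.
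We lift the section measurably to $\tilde a$ and require that $\tilde c(g,\om)\tilde a(\om)=\tilde a(g\om)$.
In both cases we regard $\tilde c$ as a cocycle on $\bS=\R^2\cup\{\infty\}$.

Over any ergodic extension, every ergodic invariant measure $\lambda$ for $c$ lifts to one for $\tilde c$.
Indeed, let $\sigma:\Sigma\to\R^2$ be a Borel section, and for $y=(\om,x)$ define $\beta(g,y)\in\pi$ by
$$\beta(g,y)\,\tilde c(g,\om)\sigma(x)=\sigma(c(g,\om)x).$$
Then $\beta$ is a cocycle.
The group $\pi$ is free-by-cyclic, so $\beta(g,y)=b(gy)b(y)^{-1}$ by Proposition \ref{prop:free}.
The map $y\mapsto(\om,b(y)^{-1}\sigma(x))$ is equivariant and carries $\lambda$ to the required lift.
The translates of a lift by $\pi$ are lifts too, so $\tilde c$ is full by Lemma \ref{lem:full}.

Let $\hat\Om$ be an extension over which $\tilde c$ splits, and let $\tilde J$ be its space of invariant sections.
By Theorem \ref{thm:sphere}, the complement in $\tilde J$ of the constant section $\infty$ is a plane.
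The group $\pi$ acts freely on this plane.
It acts properly, because a convergent sequence of sections has a subsequence that converges almost everywhere.
The quotient is a surface with fundamental group $\pi$, hence is homeomorphic to $\Sigma$.
The lifting property shows that $c$ splits over $\hat\Om$, and that the continuous projection $\tilde J\setminus\{\infty\}\to J(\hat\Om)$ is onto.
By ergodicity its fibres are the $\pi$-orbits.
It therefore induces a homeomorphism from the compact quotient to $J(\hat\Om)$.
\end{proof}

\subsection{Descent}\label{sec:descent}

Let $c$ and $\hat\Om$ be as in Proposition \ref{prop:surface}, and put $J=J(\hat\Om)$.
We write $\om$ for the image in $\Om$ of a point $\hat\om\in\hat\Om$.
The \emph{type} of $a=(a_1,\dots,a_k)\in J^k$ is the law $\tp(a)\in\cE(\Om,\Sigma^k)$ of $(\om,a_1(\hat\om),\dots,a_k(\hat\om))$.
It depends continuously on $a$ and determines the distances $D(a_i,a_j)$.
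The bijections of $J$ that preserve all types thus form a compact group $K$ of isometries.

\begin{lemma}\label{lem:types}
\begin{enumerate}[(i)]
\item The type induces a homeomorphism $J^k/K\to\cE(\Om,\Sigma^k)$.
\item Let $Q$ be a probability measure on $J$ and $T$ an automorphism of the measure space $(J,Q)$.
If $T$ preserves the type of almost every $k$-tuple for every $k$, then $T$ agrees almost everywhere with an element of $K$.
\end{enumerate}
\end{lemma}

\begin{proof}
(i) Given $\lambda\in\cE(\Om,\Sigma^k)$, take an ergodic joining of $\lambda$ with $\hat\Om$ over $\Om$.
Its $k$ coordinates are invariant sections, which lie in $J$ because $c$ splits.
So $\tp$ is onto.
If $\tp(a)=\tp(b)$, then $a$ and $b$ define two factor maps from $\hat\Om$ to the same system.
Let $\Om'$ be an ergodic joining of two copies of $\hat\Om$ over this factor.
Its two projections induce type-preserving bijections $\iota_1,\iota_2:J\to J(\Om')$ with $\iota_1(a)=\iota_2(b)$.
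Then $\iota_2^{-1}\iota_1\in K$ sends $a$ to $b$.
We conclude by compactness.

(ii) Choose a $Q^\N$-generic sequence $(b_i)$.
Both $(b_i)$ and $(Tb_i)$ are dense in $\supp Q$.
By (i) and the compactness of $K$, some $\kappa\in K$ satisfies $\kappa b_i=Tb_i$ for all $i$.
For almost every $b$, the points $Tb$ and $\kappa b$ of $\supp Q$ are at the same distance from each $Tb_i$.
Hence they are equal.
\end{proof}

Now let $\mu\in\cM(\Om,\Sigma)$ be invariant, with fibre measures $\mu_\om$.
Write $\mu^k\in\cM(\Om,\Sigma^k)$ for the measure with fibres $\mu_\om^{\otimes k}$, and
$$\tau_k:\Om\times\Sigma^k\to\cE(\Om,\Sigma^k)$$
for the invariant map giving its ergodic decomposition.
Let $\hat\mu$ be the pull-back of $\mu$ to $\hat\Om\times\Sigma$.
Its ergodic components are graphs, so its ergodic decomposition is given by an invariant map $e:\hat\Om\times\Sigma\to J$.
Let $Q$ be the law of $e$.
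The map $(\hat\om,x)\mapsto(\hat\om,e(\hat\om,x))$ identifies $\hat\mu$ with the product of $\hat\Om$ and the trivial system $(J,Q)$.
In the same way $\mu^k$ is the average of the types $\tp(a)$ for $a$ distributed according to $Q^k$.
By uniqueness of the ergodic decomposition, almost every $\hat\om$ is \emph{good} in the following sense: the map $e_{\hat\om}=e(\hat\om,\cdot)$ is an isomorphism from $(\Sigma,\mu_\om)$ to $(J,Q)$, and
\begin{equation}\label{eq:good}
\tau_k(\om,x_1,\dots,x_k)=\tp(e_{\hat\om}x_1,\dots,e_{\hat\om}x_k)\qquad\mu_\om^{\otimes k}\text{-a.e., for all }k.
\end{equation}

\begin{proof}[Proof of Theorem \ref{thm:main}]
We first reduce to the case where $\supp Q=J$.
Suppose for a moment that $\mu=\tp(a)$ with $a\in J$.
Then $(\hat\om,x)\mapsto(\om,a(\hat\om),x)$ sends $\hat\mu$ to $\mu^2$, so that
$$\int\tp(a,b)\,dQ(b)=\mu^2=\iint\tp(b',b)\,dQ(b')\,dQ(b).$$
By uniqueness of the ergodic decomposition, $D(a,b)$ and $D(b',b)$ have the same law.
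As $J$ is compact, this law charges every neighbourhood of $0$.
Hence $a\in\supp Q$.
Given an arbitrary $\mu$ and a dense sequence $(a_i)_{i\geq1}$ of $J$, we may now replace $\mu$ by $\frac12\mu+\sum_i2^{-i-1}\tp(a_i)$.
The conclusion for this measure implies the conclusion for $\mu$, and the new $Q$ is fully supported.

Choose measurably a good point $\hat\om$ over almost every $\om$, and put $\phi_\om=e_{\hat\om}$.
Since the maps $\tau_k$ are invariant, \eqref{eq:good} shows that
$$\phi_{g\om}\circ c(g,\om)\circ\phi_\om^{-1}$$
satisfies the hypothesis of Lemma \ref{lem:types}(ii).
It agrees almost everywhere with some $\rho(g,\om)\in K$, which is unique because $Q$ is fully supported.
Uniqueness gives the cocycle identity.
The map $\rho$ is measurable, since the compact group $K$ embeds topologically in the space of measurable maps from $(J,Q)$ to $J$.
It remains to identify $J$ with $\Sigma$ by Proposition \ref{prop:surface}.
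On the sphere, Theorem \ref{thm:Ker} allows us to choose this identification so that $K\subset\mathrm O(3)$.
\end{proof}

\section{Lattices and a class of examples}\label{sec:examples}

{\bf Irreducible lattices.}
We apply the results above to the Kazhdan factor, and use the dimension of $J$ to control the other factors.

\begin{proof}[Proof of Corollary \ref{cor:lattice}]
Let $\Gamma$ act on $\bS$ preserving a fully supported probability measure $\nu$.
In the lattice case write $H=G\cdot G'$, where $G$ is a Kazhdan simple factor and $G'$ is the product of the others.
If $\Gamma$ is a countable Kazhdan group, take $H=G=\Gamma$ and $G'$ trivial.
Put $\Om=H/\Gamma$, on which $G$ is ergodic by Moore's theorem.
Inducing the action of $\Gamma$ gives a cocycle $H\times\Om\to\Homeo(\bS)$ that preserves the constant family $\mu_\om=\nu$.
Its restriction to $G$ is full and untwisted, so Subsection \ref{sec:descent} applies to it.

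The group $G'$ commutes with $G$.
It thus acts continuously on $\cE_k=\cE(\Om,(\bS)^k)$, and $\tau_k$ is equivariant.
In particular the law of $\tau_k$ is $G'$-invariant.
We show by induction that $G'$ fixes almost every point of $\cE_k$, starting from the single point $\cE_0$.
By Lemma \ref{lem:types}(i) and Theorem \ref{thm:Ker}, each fibre of $\cE_k\to\cE_{k-1}$ is a quotient of $\bS$ by a closed subgroup of $\mathrm O(3)$.
By the induction hypothesis almost every $G'$-orbit in $\cE_k$ lies in such a fibre, so it has dimension at most two.
By the Borel density theorem the Lie algebra of almost every stabiliser is an ideal.
A semisimple Lie algebra has no ideal of codimension one or two, so almost every orbit is a point.

The maps $\tau_k$ are therefore $H$-invariant.
In other words, they do not depend on $\om$ and are $\Gamma$-invariant functions on $(\bS)^k$.
Fix a generic good point $\hat\om$ and put $\phi=e_{\hat\om}$.
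By \eqref{eq:good} and Lemma \ref{lem:types}(ii), each $\phi\gamma\phi^{-1}$ with $\gamma\in\Gamma$ agrees almost everywhere with an element of $K$.
We obtain a morphism $\Gamma\to K_1/K_0$, where $K_1\subset K$ is the stabiliser of $Q$ and $K_0$ is the subgroup fixing $\supp Q$ pointwise.
Its kernel fixes $\nu$-almost every point, hence acts trivially on $\bS$.

The identity component of the compact Lie group $K_1/K_0$ is abelian or is $\mathrm{SO}(3)$.
If $\Gamma$ is Kazhdan, then its image in such a group is finite \cite{Zim84a}.
Otherwise $H$ has rank at least two, and we use the theorems of Margulis \cite{Mar}.
Finite index subgroups of $\Gamma$ have finite abelianisation, and they have a dense image in $\mathrm{SO}(3)$ only if all factors of $H$ are of type $A_1$.
No non-compact group of type $A_1$ is Kazhdan, so the image is again finite.
\end{proof}

{\bf Rotations do occur.}
Let $\Gamma$ be an infinite countable Kazhdan group and consider the Bernoulli shift $\hat\Om=\mathrm{SO}(3)^\Gamma$.
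Diagonal right multiplication by $\mathrm{SO}(3)$ is free and commutes with the shift.
Hence
$$\hat\Om/\mathrm{SO}(2)\longrightarrow\hat\Om/\mathrm{SO}(3)=\Om$$
is a bundle of round spheres given by a cocycle of rotations.
The total space is ergodic and the fibre measures have no atoms.
So the group $K$ of Definition \ref{def:isometric} cannot be taken finite, in contrast with the case of actions.

{\bf The role of the hypotheses.}
The linear action of $\mathrm{SL}_2(\Z)$ on the sphere $(\R^2/\Z^2)/\pm1$ preserves area and is weakly mixing, so property (T) cannot be omitted.
The linear action of $\mathrm{SL}_3(\Z)$ on $\R^3/\Z^3$ is weakly mixing too, so Theorem \ref{thm:main} fails for three-dimensional fibres.
Finally, the action of $\mathrm{SL}_3(\Z)$ on the sphere of rays of $\R^3$ preserves no probability measure.
It has no invariant section over any system, so Theorem \ref{thm:sphere} fails without fullness.

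\begin{thebibliography}{99}

\bibitem{AS} S.~Adams and R.~Spatzier, \emph{Kazhdan groups, cocycles and trees}, Amer. J. Math. 112 (1990), 271--287.

\bibitem{BHV} B.~Bekka, P.~de la Harpe and A.~Valette, \emph{Kazhdan's property (T)}, Cambridge University Press, 2008.

\bibitem{Bing} R.~H.~Bing, \emph{The Kline sphere characterization problem}, Bull. Amer. Math. Soc. 52 (1946), 644--653.

\bibitem{BFH} A.~Brown, D.~Fisher and S.~Hurtado, \emph{Zimmer's conjecture: subexponential growth, measure rigidity, and strong property (T)}, Ann. of Math. 196 (2022), 891--940.

\bibitem{FM} B.~Farb and D.~Margalit, \emph{A primer on mapping class groups}, Princeton University Press, 2012.

\bibitem{Fis} D.~Fisher, \emph{Groups acting on manifolds: around the Zimmer program}, in Geometry, rigidity, and group actions, University of Chicago Press, 2011, 72--157.

\bibitem{FH} J.~Franks and M.~Handel, \emph{Area preserving group actions on surfaces}, Geom. Topol. 7 (2003), 757--771.

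\bibitem{GG} J.-M.~Gambaudo and \'E.~Ghys, \emph{Commutators and diffeomorphisms of surfaces}, Ergodic Theory Dynam. Systems 24 (2004), 1591--1617.

\bibitem{GW} E.~Glasner and B.~Weiss, \emph{Kazhdan's property T and the geometry of the collection of invariant measures}, Geom. Funct. Anal. 7 (1997), 917--935.

\bibitem{GHL} V.~Guirardel, C.~Horbez and J.~L\'ecureux, \emph{Cocycle superrigidity from higher rank lattices to $\mathrm{Out}(F_N)$}, J. Mod. Dyn. 18 (2022), 291--344.

\bibitem{Ker} B.~de Ker\'ekj\'art\'o, \emph{Sur les groupes compacts de transformations topologiques des surfaces}, Acta Math. 74 (1941), 129--173.

\bibitem{Kol} B.~Kolev, \emph{Sous-groupes compacts d'hom\'eomorphismes de la sph\`ere}, Enseign. Math. 52 (2006), 193--214.

\bibitem{LM} H.~Lee and N.~Miller, \emph{Groups with Property (T) and the Zimmer program}, arXiv:2612.17293.

\bibitem{Mar} G.~A.~Margulis, \emph{Discrete subgroups of semisimple Lie groups}, Springer, 1991.

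\bibitem{Nav} A.~Navas, \emph{Reduction of cocycles and groups of diffeomorphisms of the circle}, Bull. Belg. Math. Soc. Simon Stevin 13 (2006), 193--205.

\bibitem{Pol} L.~Polterovich, \emph{Growth of maps, distortion in groups and symplectic geometry}, Invent. Math. 150 (2002), 655--686.

\bibitem{RN} C.~Ryll-Nardzewski, \emph{On stationary sequences of random variables and the de Finetti's equivalence}, Colloq. Math. 4 (1957), 149--156.

\bibitem{Why35} G.~T.~Whyburn, \emph{On sequences and limiting sets}, Fund. Math. 25 (1935), 408--426.

\bibitem{Why42} G.~T.~Whyburn, \emph{Analytic topology}, Amer. Math. Soc. Colloq. Publ. 28, 1942.

\bibitem{WZ} D.~Witte and R.~J.~Zimmer, \emph{Actions of semisimple Lie groups on circle bundles}, Geom. Dedicata 87 (2001), 91--121.

\bibitem{Zim84a} R.~J.~Zimmer, \emph{Kazhdan groups acting on compact manifolds}, Invent. Math. 75 (1984), 425--436.

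\bibitem{Zim84b} R.~J.~Zimmer, \emph{Ergodic theory and semisimple groups}, Birkh\"auser, 1984.

\end{thebibliography}

\end{document}
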